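\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{claim}{Claim}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\sm}{\setminus}

\title{Decomposing Eulerian digraphs into $O(n\log\log\Delta)$ cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A digraph is Eulerian if the in-degree of every vertex equals its out-degree.
Bienia and Meyniel, Dean, and Bollob\'as and Scott conjectured that the arcs of an Eulerian digraph on $n$ vertices can be partitioned into $O(n)$ directed cycles.
The best bound so far is $O(n\log\Delta)$, where $\Delta$ is the maximum degree, and is due to Knierim, Larcher, Martinsson and Noever.

We show that $O(n\log\log\Delta)$ cycles suffice.
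The proof uses search arguments that were developed for finding long cycles in random subgraphs.
\end{abstract}

\section{Introduction}

In the 1960s Erd\H{o}s and Gallai conjectured that the edges of an Eulerian graph on $n$ vertices can be partitioned into $O(n)$ cycles.
Removing longest cycles one after another gives the bound $O(n\log n)$.
Conlon, Fox and Sudakov~\cite{CFS14} lowered this to $O(n\log\log n)$,
Buci\'c and Montgomery~\cite{BM24} lowered it to $O(n\log^* n)$,
and proofs of the conjecture appeared in 2026~\cite{OAI26,Kim26}.

The same question for digraphs was raised by Bienia and Meyniel~\cite{BM86}, Dean~\cite{Dea86}, and Bollob\'as and Scott~\cite{BS96}.
We call a digraph \emph{Eulerian} if every vertex has equal in- and out-degree.
These are exactly the digraphs that have a \emph{decomposition} into cycles, that is, a partition of the arc set into directed cycles.

\begin{conjecture}\label{conj: linear}
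Every Eulerian digraph on $n$ vertices can be decomposed into $O(n)$ cycles.
\end{conjecture}

Conjecture~\ref{conj: linear} contains the undirected statement, because every Eulerian graph has an Eulerian orientation.
Much less is known about it.
One reason is that large average degree does not force an Eulerian subdigraph of large minimum degree~\cite{HMSSY13}.
The best bound in the literature is the following.

\begin{theorem}[Knierim, Larcher, Martinsson, Noever~\cite{KLMN21}]\label{thm: old}
Every Eulerian digraph on $n$ vertices with maximum out-degree at most $\Delta$, where $\Delta\geq 2$, can be decomposed into $O(n\log\Delta)$ cycles.
\end{theorem}

Our result replaces the logarithm by a double logarithm.

\begin{theorem}\label{thm: main}
Every Eulerian digraph on $n$ vertices with maximum out-degree at most $\Delta$, where $\Delta\geq 3$, can be decomposed into $O(n\log\log\Delta)$ cycles.
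\end{theorem}

In particular, $O(n\log\log n)$ cycles always suffice, which extends the bound of Conlon, Fox and Sudakov quoted above to digraphs.
Applying Theorem~\ref{thm: main} to a maximal Eulerian subdigraph shows that any digraph can be made acyclic by deleting $O(n\log\log n)$ arc-disjoint cycles.
We do not reach a linear bound, so Conjecture~\ref{conj: linear} itself remains open.

Our starting point is the work of Ehard and Joos~\cite{EJ15} on long cycles in random subgraphs, which builds on Riordan~\cite{Rio14} and on Krivelevich, Lee and Sudakov~\cite{KLS15}.
There a random subgraph of density $p$ is explored by depth-first search, and two facts drive the argument.
First, only $O(n/p)$ edges are ever tested, and all other edges respect the search forest.
Second, in the explored graph the finished vertices have no neighbors among the unvisited ones, so the stack is long when they expand.
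We use a directed form of each fact, although Theorem~\ref{thm: main} is a deterministic statement.

The first fact lets us close heavy paths into cycles.
With heavy cycles we destroy all small dense spots of the digraph, at a cost of $O(n\log\log\Delta)$ cycles.
Afterwards small sets expand in every subdigraph of large minimum out-degree.
The second fact then provides cycles that are longer, by a factor of order $\log\Delta$, than those behind Theorem~\ref{thm: old}.
When no such cycle is left, a few arcs meet all remaining cycles, and we use heavy cycles once more.

\section{Preliminaries}

All digraphs are finite and have neither loops nor parallel arcs.
Both $uv$ and $vu$ may be present, and then they form a cycle.
Paths and cycles are directed, and a single vertex is a path.
Eulerian digraphs need not be connected, but a connected one is strongly connected.
Deleting a cycle means deleting its arcs, which keeps a digraph Eulerian.
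A \emph{feedback arc set} is a set of arcs meeting every cycle.
We write $N^+(R)$ for the set of all out-neighbors of vertices in $R$; this set may intersect $R$.
A \emph{$p$-random} set contains every vertex independently with probability $p$.
Logarithms without a base are natural, and the constants in $O(\cdot)$ are absolute.

Besides the minimax theorem for finite zero-sum games, we need two standard tools.

\begin{theorem}[Chernoff's inequality~\cite{AS04}]
A binomial random variable with mean $\mu$ is less than $\mu/2$ with probability at most $e^{-\mu/8}$.
\end{theorem}

\begin{theorem}[Local Lemma~\cite{AS04}]
Consider finitely many events, each of probability at most $p$ and each mutually independent of all but at most $d$ of the others.
If $ep(d+1)\leq 1$, then with positive probability none of them occurs.
\end{theorem}

Next we describe our search.
Let $D$ be a digraph with a linear order $\prec$ on its vertices, and let $X\subseteq V(D)$.
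For a vertex $v$, let $a_X(v)$ be the smallest vertex $y$ for which there is a $y,v$-path whose vertices other than $v$ all lie in $X$.

The search has one phase for every vertex $y$, and the phases are executed in the order $\prec$.
At the beginning of its phase, $y$ is declared \emph{reached}.
As long as there are reached vertices that are not yet tested, we take the smallest such vertex $u$ and \emph{test} whether $u\in X$.
If the answer is positive, then all out-neighbors of $u$ are declared reached.
We use the following properties.
\begin{enumerate}[(I)]
\item\label{S1} We have $a_X(v)\preceq v$, and $a_X(v)$ does not depend on whether $v\in X$.
\item\label{S2} If $X\subseteq Y$, then $a_Y(v)\preceq a_X(v)$.
\item\label{S3} Every vertex $v$ is first reached, and is tested, in the phase of $a_X(v)$.
\end{enumerate}
The first two are immediate.
For the third, consider the set of vertices reached by the end of the phase of $y$.
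It is the smallest set that contains all vertices up to $y$ and contains all out-neighbors of its members in $X$.
Hence it equals $\{v: a_X(v)\preceq y\}$.

\section{Auxiliary Results}

We collect three lemmas on searches.
The first one is our version of the bound on the number of tested edges in~\cite{EJ15,Rio14}.
We call an arc $uv$ \emph{lost} for $X$ if $a_X(u)\prec a_X(v)$.

\begin{lemma}\label{lem: lost}
If $D$ has $n$ vertices and $X$ is $p$-random, then the expected number of lost arcs is at most $n/p$.
\end{lemma}
\begin{proof}
Fix a vertex $v$, and let $T_v$ be the number of in-neighbors of $v$ that are tested while $v$ is not yet reached.
Given the history of the search, each such test is positive with probability $p$.
At most one of them is positive, since $v$ is reached afterwards.
Thus $p\,\bE T_v\leq 1$.
By~(\ref{S3}), at most $T_v$ lost arcs end in $v$.
\end{proof}

The next lemma compares two independent searches.

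\begin{lemma}\label{lem: compare}
Let $X$ be $p$-random with $p\geq \frac14$, and let $Y$ be $\frac1{28}$-random and independent of $X$.
Then $\bP[a_Y(v)\prec a_X(v)]\leq \frac18$ for every vertex $v$.
\end{lemma}
\begin{proof}
We may generate $X$ so that it contains seven $\frac1{28}$-random sets $Y_1,\ldots,Y_7$, where $Y,Y_1,\ldots,Y_7$ are independent.
If $a_Y(v)\prec a_X(v)$, then by~(\ref{S2}) the vertex $a_Y(v)$ is strictly smaller than each $a_{Y_i}(v)$.
By symmetry, this has probability at most $\frac18$.
\end{proof}

The third lemma concerns depth-first search.
It is a directed variant of an argument of Krivelevich~\cite{Kri19} for locally expanding graphs.

\begin{lemma}\label{lem: dfs}
Let $r$ be a positive integer and let $G$ be a non-empty digraph of minimum out-degree at least $2r$.
Then there are a set $R$ with $r\leq |R|<2r$ and a cycle that contains every vertex of $N^+(R)\sm R$.
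\end{lemma}
\begin{proof}
Consider pairs $(P,R)$, where $P$ is a path with last vertex $v$ and $R$ is a set of at least $r$ vertices outside $P$, such that
\begin{enumerate}[(i)]
\item $N^+(R)\subseteq R\cup V(P)$, and
\item every vertex of $R$ can be reached from $v$ in $G[R\cup\{v\}]$.
\end{enumerate}
Here $P$ plays the role of the stack and $R$ that of the finished vertices.
Such a pair exists: let $P$ be a single vertex and let $R$ consist of all other vertices reachable from it.
We choose a pair with $|R|$ minimal.

For an out-neighbor $y\in R$ of $v$, let $R_y$ be the set of vertices reachable from $y$ in $G[R]$.
These sets cover $R$, and every union of some of them satisfies (i) and (ii).
If $|R_y|>r$, then extending $P$ by $y$ and replacing $R$ by $R_y\sm\{y\}$ contradicts the minimality.
Hence $|R_y|\leq r$ for all $y$.
If we unite these sets one at a time, then the first union with at least $r$ vertices has fewer than $2r$ vertices.
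Thus $|R|<2r$ by minimality.

The degree condition now implies that $N^+(R)\sm R$ is non-empty, and by (i) this set lies on $P$.
Let $x$ be its first vertex on $P$, and let $u\in R$ be an in-neighbor of $x$.
The desired cycle follows $P$ from $x$ to $v$, continues through $R$ to $u$, and ends with the arc $ux$.
\end{proof}

\section{Heavy Cycles}

In this section we show that weighted Eulerian digraphs contain heavy cycles.
A bound of this form was conjectured by Bollob\'as and Scott~\cite[Conjecture~6]{BS96}.
We need it as a tool, and as we know of no published proof, we give one in full.

For paths and unit weights, Mubayi and Verstra\"ete~\cite{MV26} obtained the optimal bound by an argument that they attribute to GPT-6 Astra; see also Riordan and Scott~\cite{RS26}.
From~\cite{MV26} we take the idea of comparing longest paths inside a random set at the two ends of an arc and summing by the Margulis--Russo formula.
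Lemmas~\ref{lem: lost} and~\ref{lem: compare} allow us to close these paths.
For a subdigraph $H$, we write $w(H)$ for the total weight of its arcs.

\begin{lemma}\label{lem: heavy}
Let $D$ be an Eulerian digraph on $n$ vertices with at least one arc, and let $w$ be a non-negative weight function on its arcs.
Then $D$ contains a cycle of weight at least $\frac{w(D)}{120n}$.
\end{lemma}

\begin{proof}
Let $t$ be the largest weight of a cycle.
We show that $w(D)\leq 120tn$.
By summing over the components, we may assume that $D$ is strongly connected.

Fix a vertex $z$.
Let $\prec$ order the vertices by their distance from $z$, and let $\prec'$ order them by their distance to $z$, with ties broken arbitrarily.
We define $a_X$ with respect to $D$ and $\prec$.
Let $b_X$ be the corresponding function for the reverse of $D$ and $\prec'$.

Fix a decomposition of $D$ into cycles, and let $Y$ be a $\frac1{28}$-random set.
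Let $D'$ be the spanning subdigraph formed by those cycles of the decomposition on which both $a_Y$ and $b_Y$ are constant.
Every other cycle of the decomposition contains an arc that is lost for $Y$ in $D$ or in the reverse of $D$.
Hence Lemma~\ref{lem: lost} gives
\begin{align}\label{eq: loss}
	\bE\big[w(D)-w(D')\big]\leq 56tn.
\end{align}
For the moment we regard $Y$ as fixed.
A vertex $v$ is an \emph{entrance} for a set $X$ if $a_X(v)\preceq a_Y(v)$, and an \emph{exit} for $X$ if $b_X(v)\preceq' b_Y(v)$.

\begin{claim}
If a path $P$ in $D'$ avoids $X$, starts at an entrance for $X$ and ends at an exit for $X$, then $w(P)\leq t$.
\end{claim}
\begin{proof}
Let $P$ run from $u$ to $v$, where we may assume $u\neq v$, and let $y=a_X(u)$.
As $a_Y$ is constant on $P$, every vertex $x$ of $P$ satisfies
\[
	x\succeq a_Y(x)=a_Y(u)\succeq y.
\]
On a shortest $z,y$-path, all vertices other than $y$ are smaller than $y$, so they are not on $P$.
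We continue this path by a $y,u$-path whose vertices other than $u$ lie in $X$.
This gives a walk from $z$ to $u$ that meets $P$ only in $u$.
In the same way, there is a walk from $v$ to $z$ that meets $P$ only in $v$.
Together they contain a $v,u$-path, which forms a cycle of $D$ with $P$.
Since the weights are non-negative, $w(P)\leq t$.
\end{proof}

Let $v$ be a vertex and let $X,Z\subseteq V(D)\sm\{v\}$ be disjoint.
Consider the paths in $D'$ that start at an entrance for $X$, end at $v$, and have all vertices other than $v$ in $Z$.
Let $f_v(X,Z)$ be the minimum of $t$ and the largest weight of such a path, and let $f_v(X,Z)=0$ if there is no such path.
By~(\ref{S2}), $f_v$ is non-decreasing in $X$, and it is clearly non-decreasing in $Z$.

Let $uv$ be an arc of $D'$ and let $X,Z\subseteq V(D)\sm\{u,v\}$ be disjoint.
We have
\begin{align}\label{eq: step}
	f_v(X,Z\cup\{u\})\geq f_u(X,Z)+w(uv)\,I_{uv}(X),
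\end{align}
where $I_{uv}(X)=1$ if $u$ is an entrance and $v$ is an exit for $X$, and $I_{uv}(X)=0$ otherwise.
Indeed, every path considered for $f_u(X,Z)$ can be extended by $uv$, which settles the case $I_{uv}(X)=0$.
If $I_{uv}(X)=1$, then there is at least one such path, namely the vertex $u$.
By the claim, the extension of the heaviest one has weight at most $t$, and \eqref{eq: step} follows.

Now let $0\leq q\leq \frac12$ and $p=e^q/4$, so that $\frac14\leq p\leq\frac12$.
Independently for each vertex, we put it into $X$ with probability $p$, into $Z$ with probability $q$, and into neither set otherwise.
Let $g_v=\bE f_v(X\sm\{v\},Z\sm\{v\})$.
For $y\neq v$, we write $X^*=X\sm\{v,y\}$ and $Z^*=Z\sm\{v,y\}$, and we define the non-negative numbers
\begin{align*}
	A_v(y)&=\bE\big[f_v(X^*\cup\{y\},Z^*)-f_v(X^*,Z^*)\big],\\
	B_v(y)&=\bE\big[f_v(X^*,Z^*\cup\{y\})-f_v(X^*,Z^*)\big].
\end{align*}
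Conditioning on the choice made for $y$ gives
\begin{align}\label{eq: condition}
	g_v=\bE f_v(X^*,Z^*)+pA_v(y)+qB_v(y).
\end{align}
If every vertex $y$ had its own probabilities $p_y$ and $q_y$, the same identity would show that the partial derivatives of $g_v$ are $A_v(y)$ and $B_v(y)$.
As $\frac{dp}{dq}=p$, the chain rule yields
\begin{align}\label{eq: russo}
	\frac{dg_v}{dq}=\sum_{y\neq v}\big(pA_v(y)+B_v(y)\big).
\end{align}

For an arc $uv$ of $D$, let $\pi_q(uv)=\bE I_{uv}(X\sm\{u,v\})$.
By \eqref{eq: step} and \eqref{eq: condition}, every arc $uv$ of $D'$ satisfies
\begin{align*}
	w(uv)\pi_q(uv)\leq g_v-g_u+(1-q)B_v(u)+qB_u(v)+pA_u(v).
\end{align*}
We sum this over all arcs of $D'$.
The terms $g_v-g_u$ cancel, because $D'$ is Eulerian.
As there are no parallel arcs, each $B_v(y)$ receives a coefficient of at most $(1-q)+q=1$, and each $A_v(y)$ a coefficient of at most $p$.
By \eqref{eq: russo} and $0\leq g_v\leq t$, we obtain
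\begin{align}\label{eq: integral}
	\int_0^{1/2}\sum_{uv\in E(D')}w(uv)\pi_q(uv)\,dq
	\leq \int_0^{1/2}\sum_{v}\frac{dg_v}{dq}\,dq\leq tn.
\end{align}

Finally, we average over $Y$.
Let $uv$ be an arc of $D$.
The set $X\sm\{v\}$ is distributed as $X$ conditioned on $v\notin X$, and this event has probability at least $\frac12$.
Hence, by~(\ref{S1}) and Lemma~\ref{lem: compare}, $u$ fails to be an entrance for $X\sm\{u,v\}$ with probability at most $\frac14$.
Likewise, $v$ fails to be an exit with probability at most $\frac14$.
Thus the average of $\pi_q(uv)$ over $Y$ is at least $\frac12$.
Since $\pi_q\leq 1$, it follows from \eqref{eq: loss} and \eqref{eq: integral} that
\begin{align*}
	\frac12\left(\frac{w(D)}{2}-56tn\right)\leq tn.
\end{align*}
Therefore $w(D)\leq 116tn$, which completes the proof.
\end{proof}

We use Lemma~\ref{lem: heavy} through the following two consequences.

\begin{lemma}\label{lem: random cycle}
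Let $D$ be an Eulerian digraph on $n$ vertices with at least one arc.
There is a random cycle of $D$ that contains each arc with probability at least $\frac1{120n}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem: heavy}, for every probability distribution on the arcs, some cycle has measure at least $\frac1{120n}$.
The statement follows from the minimax theorem.
\end{proof}

\begin{lemma}\label{lem: feedback}
Let $K\geq 1$.
If an Eulerian digraph on $n$ vertices has a feedback arc set $F$ with $|F|\leq Kn$, then it can be decomposed into at most $120n\log K+2n$ cycles.
\end{lemma}
\begin{proof}
We give weight $1$ to the arcs in $F$ and weight $0$ to all others, and we repeatedly delete a cycle given by Lemma~\ref{lem: heavy}.
Each step multiplies the number of remaining arcs of $F$ by at most $1-\frac1{120n}$.
After at most $\lceil 120n\log K\rceil$ steps, at most $n$ of them are left.
Every remaining cycle contains one of these arcs, so any decomposition of the remaining digraph has at most $n$ cycles.
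\end{proof}

\section{Long Cycles in Thin Digraphs}

From now on, $s$ is a sufficiently large integer, which will be about $\log_2\Delta$.
For a vertex set $R$ and a vertex $y$, let $d(R,y)$ be the number of arcs from $R$ to $y$.
We say that $y$ is \emph{crowded} by $R$ if $d(R,y)>s^2$.
A digraph is \emph{thin} if all its in- and out-degrees are less than $2^s$ and every set of at most $s^5$ vertices crowds at most $2s^{22}$ vertices.
Note that every subdigraph of a thin digraph is thin.

Following Knierim, Larcher, Martinsson and Noever~\cite{KLMN21}, we measure a cycle by the sum of the inverse out-degrees of its vertices.
They find cycles for which this sum is at least a constant.
In thin digraphs we gain a factor $s$.

\begin{lemma}\label{lem: long}
Every non-empty thin digraph $G$ of minimum out-degree at least $s^{24}$ contains a cycle $C$ with
\begin{align*}
	\sum_{v\in V(C)}\frac1{d_G^+(v)}\geq s.
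\end{align*}
\end{lemma}
\begin{proof}
A vertex $u$ has \emph{type} $i\in\{0,\ldots,s-1\}$ if $2^i\leq d_G^+(u)<2^{i+1}$.
We color the vertices independently and uniformly with the colors $0,\ldots,s-1$.
Let $G'$ be the spanning subdigraph containing those arcs $uv$ for which the color of $v$ equals the type of $u$.

By Chernoff's inequality, the event $d^+_{G'}(u)<\frac{d_G^+(u)}{2s}$ has probability at most $e^{-s^{23}/8}$.
It is determined by the colors of the out-neighbors of $u$, so it is mutually independent of all but fewer than $4^s$ of the other such events.
By the Local Lemma, we can fix a coloring for which none of these events occurs.

We apply Lemma~\ref{lem: dfs} to $G'$ with $r=s^6$.
This gives a set $R$ with $s^6\leq|R|<2s^6$ and a cycle $C$ of $G'$ containing $N^+_{G'}(R)\sm R$.
There is a set $R'\subseteq R$ of exactly $s^5$ vertices of the same type $i$, and we have $2^i>s^{24}/2$.
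The number of vertices that lie in $R$ or are crowded by $R'$ is at most
\begin{align*}
	2s^6+2s^{22}\leq \frac{2^i}{4s}.
\end{align*}
Hence, in $G'$, every vertex of $R'$ sends at least $\frac{2^i}{4s}$ arcs to the other vertices.
Each of those receives at most $s^2$ arcs from $R'$, and so
\begin{align*}
	\big|N^+_{G'}(R')\sm R\big|\geq \frac{s^5}{s^2}\cdot\frac{2^i}{4s}=\frac{s^2\,2^i}{4}.
\end{align*}
All these vertices lie on $C$ and have color $i$.
As $C$ is a cycle of $G'$, their predecessors on $C$ are distinct vertices of type $i$.
Each of them contributes more than $2^{-i-1}$ to the sum, which is therefore at least $s^2/8\geq s$.
\end{proof}

The next lemma uses the harmonic counting argument of~\cite{KLMN21}.

\begin{lemma}\label{lem: peel}
From every thin digraph on at most $n$ vertices, we can delete at most $n$ arc-disjoint cycles such that the remaining digraph has a feedback arc set of size at most $s^{24}n$.
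\end{lemma}
\begin{proof}
We work with a copy $G$ of the digraph and a set $F$, which is initially empty.
As long as $G$ has a vertex, we do the following.
If some vertex has out-degree less than $s^{24}$ in $G$, then we add its current out-arcs to $F$ and remove this vertex from $G$.
Otherwise we delete a cycle given by Lemma~\ref{lem: long}.

The quantity
\begin{align*}
	\sum_{v\in V(G)}\ \sum_{j=1}^{d_G^+(v)}\frac1j
\end{align*}
is initially at most $sn$, because all out-degrees are less than $2^s$.
It never increases, and it drops by at least $s$ whenever we delete a cycle.
Thus we delete at most $n$ cycles, and clearly $|F|\leq s^{24}n$.

Consider a cycle of the original digraph that shares no arc with the deleted cycles.
All its arcs are still in $G$ when the first of its vertices is removed.
Hence it contains an arc of $F$.
\end{proof}

\section{Cycle Decompositions}

In this section we prove Theorem~\ref{thm: main}.
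It remains to make the digraph thin, and we do so by deleting random cycles.
The arcs of such a cycle may be strongly correlated.
Apart from Lemma~\ref{lem: random cycle}, we only use that a cycle enters and leaves every vertex at most once.

\begin{lemma}\label{lem: thinning}
Let $D$ be an Eulerian digraph on $n\geq s^5$ vertices whose out-degrees are less than $2^s$.
We can delete $O(n\log s)$ arc-disjoint cycles such that the remaining digraph $H$ has a set $V_0$ of at most $2^{-s}n$ vertices for which $H-V_0$ is thin.
\end{lemma}

\begin{proof}
Let $M=s^5$ and $B=s^{12}$.
We proceed in rounds, which are numbered downwards by $h=2M,2M-1,\ldots,s^2+1$.
Round $h$ consists of $\lceil 4000n/h\rceil$ steps.
In each step we apply Lemma~\ref{lem: random cycle} to the current digraph and delete the random cycle.
If no arc is left, we do nothing.
The number of deleted cycles is at most
\begin{align*}
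	4000n\big(1+\log(2M)\big)+2M=O(n\log s).
\end{align*}
Let $H$ be the final digraph.

\begin{claim}
A fixed set $R$ of at most $M$ vertices crowds more than $2MB$ vertices in $H$ with probability at most $2Me^{-B/M}$.
\end{claim}
\begin{proof}
Let $N=N_D^+(R)$.
For every round $h$, we have
\begin{align}\label{eq: small}
	|N|\,2^{-h/2}\leq M2^{s-s^2/2}\leq 1.
\end{align}
Below, $d(R,y)$ refers to the current digraph.
We maintain a set $Q$ of exceptional vertices, which is initially empty.
At the end of round $h$, we add to $Q$ all vertices $y$ with $d(R,y)=h$.
By induction, throughout round $h$ every $y\notin Q$ satisfies $d(R,y)\leq h$.
After the last round, $Q$ contains all vertices crowded by $R$.

During round $h$ we consider
\begin{align*}
	\Phi=\sum_{y\in N\sm Q}2^{\,d(R,y)-h},
\end{align*}
which does not increase within the round.
The round \emph{succeeds} if $\Phi\leq B$ after its last step.
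In that case at most $B$ new vertices join $Q$, and the next round starts with $\Phi\leq 2B$.
By \eqref{eq: small}, the first round starts with $\Phi\leq 1$.
So it suffices to show that, given any history, a round starting with $\Phi\leq 2B$ fails with probability at most $e^{-B/M}$.

Consider a step of round $h$ that begins with $\Phi>B$, and condition on everything before it.
Let $\xi$ be the decrease of $\Phi$ in this step.
The deleted cycle has at most $M$ arcs starting in $R$, and every term of $\Phi$ is at most $1$, so $0\leq \xi\leq M$.
The cycle has at most one arc ending in any given vertex $y$.
Hence the term of $y$ is halved with probability at least $\frac{d(R,y)}{120n}$.
By \eqref{eq: small}, the vertices with $d(R,y)<h/2$ contribute at most $1$ to $\Phi$.
It follows that
\begin{align*}
	\bE\xi\geq \frac{h/2}{120n}\cdot\frac{\Phi-1}{2}\geq\frac{hB}{960n}.
\end{align*}
Since $e^{-x}\leq 1-x/2$ for $0\leq x\leq 1$, we obtain
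\begin{align*}
	\bE e^{-\xi/M}\leq \exp\left(-\frac{hB}{1920nM}\right).
\end{align*}

Let $\Psi=e^{\Phi/M}$ if $\Phi>B$, and let $\Psi=0$ otherwise.
By the last inequality, each step multiplies the expectation of $\Psi$ by at most $\exp(-\frac{hB}{1920nM})$.
The round starts with $\Psi\leq e^{2B/M}$ and has at least $4000n/h$ steps, so it ends with $\bE\Psi\leq 1$.
If it fails, then $\Psi>e^{B/M}$ at its end.
Markov's inequality completes the proof of the claim.
\end{proof}

Let $\Gamma$ be the graph on $V(D)$ in which two vertices are adjacent if they have a common out-neighbor in $D$.
Its maximum degree is less than $4^s$.
We call a set $R$ \emph{bad} if $|R|\leq M$, the graph $\Gamma[R]$ is connected, and $R$ crowds more than $2MB$ vertices in $H$.
Let $V_0$ be the union of all bad sets.

A connected set of at most $M$ vertices containing a given vertex $v$ is the vertex set of a walk in $\Gamma$ that starts at $v$, has $2M$ steps, and is allowed to pause.
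There are at most $(4^s)^{2M}=16^{s^6}$ such walks.
By the claim,
\begin{align*}
	\bP[v\in V_0]\leq 16^{s^6}\cdot 2s^5e^{-s^7}\leq 2^{-s}.
\end{align*}
Hence we can fix an outcome with $|V_0|\leq 2^{-s}n$.

Let $R$ be any set of at most $M$ vertices outside $V_0$.
For every vertex $y$, all in-neighbors of $y$ in $R$ lie in the same component of $\Gamma[R]$.
Thus a vertex crowded by $R$ is crowded by one of these components.
There are at most $M$ components and none of them is bad, so $R$ crowds at most $2M^2B=2s^{22}$ vertices.
Therefore $H-V_0$ is thin.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $D$ be an Eulerian digraph on $n$ vertices.
If its maximum out-degree is below a suitable absolute constant, then every decomposition of $D$ has $O(n)$ cycles.
Hence we may assume that $\Delta$ is the maximum out-degree of $D$ and that $\Delta$ is large.
Let $s=\lfloor\log_2\Delta\rfloor+1$.
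Then $\Delta<2^s$ and $n>\Delta\geq s^5$.

First, we delete $O(n\log s)$ cycles according to Lemma~\ref{lem: thinning} and obtain $H$ and $V_0$.
Second, we apply Lemma~\ref{lem: peel} to $H-V_0$ and delete the resulting cycles, at most $n$ in number, from $H$.
Let $H'$ be the remaining digraph, which is Eulerian.

The digraph $H'-V_0$ has a feedback arc set of size at most $s^{24}n$.
At most $\Delta|V_0|\leq n$ arcs start in $V_0$.
Adding these arcs gives a feedback arc set of $H'$ of size at most $(s^{24}+1)n$.
By Lemma~\ref{lem: feedback}, $H'$ can be decomposed into $O(n\log s)$ cycles.
Altogether we have decomposed $D$ into $O(n\log s)=O(n\log\log\Delta)$ cycles.
\end{proof}

\end{document}
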